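\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathscr O}
\newcommand{\HC}{\mathscr H}
\newcommand{\HH}{\mathrm H}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pit}{\pi_1^{\mathrm{temp}}}
\newcommand{\pia}{\pi_1^{\mathrm{alg}}}
\newcommand{\iso}{\xrightarrow{\sim}}

\title{Anabelian reconstruction of analytic curves\\ and of their ground fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

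\begin{document}
\maketitle

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Sur un corps non archimédien algébriquement clos de caractéristique $p$, le groupe fondamental tempéré d'une courbe de Berkovich connexe, quasi-lisse et non propre détermine la courbe et son corps de base. Il en va de même en caractéristique mixte pour de larges classes de courbes, dont le demi-plan de Drinfeld sur $\C_p$.

\medskip
\textbf{Mots-clés :} groupe tempéré, courbes de Berkovich, conjecture de Grothendieck, ramification sauvage.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
Gaulhiac recovered the skeleton of certain Berkovich curves from their tempered fundamental group. We recover the curve itself and its algebraically closed ground field: every isomorphism of tempered groups comes from a unique isomorphism of curves. In characteristic $p$ this holds for \emph{all} non-proper connected quasi-smooth curves, including the affine line. In mixed characteristic it holds for curves with a non-constant bounded function, a boundary point or an annular cusp of finite length. Over $\C_p$ it holds for all curves of finite genus with non-abelian tempered group. In particular the tempered group of a Drinfeld half-plane determines the local field.
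\end{abstract}

\tableofcontents

\section*{Introduction}

André's tempered fundamental group $\pit(X)$ \cite{And} combines the finite étale coverings of a Berkovich space $X$ with the topological coverings of each of them. Over an algebraically closed field it carries no Galois action, and yet it remembers the combinatorics of a curve. This suggests a stronger question:
\begin{center}
\textit{Can an analytic curve and its ground field be rebuilt from the tempered group alone?}
\end{center}

\subsubsection*{Results of Mochizuki, Lepage, Tsujimura and Gaulhiac}

For hyperbolic algebraic curves over $\overline{\Q}_p$, the tempered group determines the dual semi-graph of the stable reduction (Mochizuki \cite{Moc}). For Mumford curves it also determines the lengths of the edges and the Berkovich topological space (Lepage \cite{Lep1,Lep2}). The last result rests on resolution of non-singularities, which Mochizuki and Tsujimura \cite{MT} have since proved for all hyperbolic curves over $\overline{\Q}_p$; see also \cite{Lep3}. In genus $0$ the group determines the moduli of the curve (Tsujimura \cite{Tsu}).

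Non-algebraic curves were first studied from this point of view by Gaulhiac. He calls a curve \emph{analytically hyperbolic} if its skeleton $S^\an(X)$ has nodes, all of them hyperbolic. He calls it \emph{analytically anabelian} if, in addition, its cusps satisfy a condition named \emph{ascendance vicinale}.

\begin{thm}[\cite{Gau1}, Théorèmes A and C]
An isomorphism between the tempered groups of two analytically anabelian curves induces an isomorphism of semi-graphs between their skeleta. An analytically hyperbolic curve is analytically anabelian if it has no cusp. In mixed characteristic it is so as well if all its cusps are annuli of finite length, or if its skeleton is finite and each cusp is such an annulus or a punctured disc.
\end{thm}

He deduces that the tempered group of a $p$-adic Drinfeld half-plane determines the residue field of the local field, and asks whether every analytically hyperbolic curve is anabelian. In \cite{Gau2} he shows that, in mixed characteristic, the tempered group of an annulus determines its length up to an error less than $2p/(p-1)$.

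\subsection*{Contents of the article}

A \emph{ground field} is a complete, algebraically closed, non-trivially valued non-archimedean field $k$ of residue characteristic $p>0$. A \emph{curve} over $k$ is a non-empty, connected, separated, quasi-smooth, strictly $k$-analytic space of dimension $1$.

An \emph{isomorphism} $(k_1,X_1)\iso(k_2,X_2)$ consists of an isomorphism of topological fields $\sigma:k_1\iso k_2$ and a $k_2$-isomorphism $X_1\widehat\otimes_\sigma k_2\iso X_2$. Here the absolute value of $k_1$ is replaced by the power of it that makes $\sigma$ isometric. We write $\mathrm{OutIsom}$ for isomorphisms of topological groups modulo inner automorphisms.

We call a curve $X$ \emph{supple} if, for every $x\in X$, the absolute Galois group of $\HC(x)$ injects into $\pit(X)$.

\bigskip
\noindent\textbf{Theorem A.} \textit{Let $X_1$ and $X_2$ be supple curves over ground fields $k_1$ and $k_2$. The natural map}
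\[
\mathrm{Isom}\big((k_1,X_1),(k_2,X_2)\big)\longrightarrow\mathrm{OutIsom}\big(\pit(X_1),\pit(X_2)\big)
\]
\textit{is bijective.}

\bigskip
For a local field $F\subset k$, let $\mathfrak D_{k/F}=\PP^{1,\an}_k\setminus\PP^1(F)$ be the Drinfeld half-plane.

\bigskip
\noindent\textbf{Proposition B.} \textit{For $i=1,2$, let $k_i$ be either a ground field of positive characteristic or $\C_{p_i}$, and let $F_i\subset k_i$ be a local field. Every outer isomorphism $\pit(\mathfrak D_{k_1/F_1})\iso\pit(\mathfrak D_{k_2/F_2})$ comes from a unique pair $(\sigma,g)$, where $\sigma:k_1\iso k_2$ maps $F_1$ onto $F_2$ and $g\in\mathrm{PGL}_2(F_2)$. In particular $F_1\simeq F_2$, and}
\[
\mathrm{Out}\big(\pit(\mathfrak D_{\C_p/\Q_p})\big)=\mathrm{PGL}_2(\Q_p)\times\Gal(\overline\Q_p/\Q_p).
\]

The \emph{genus} of a curve is the sum of its first Betti number and the genera of its points.

\bigskip
\noindent\textbf{Theorem C.} \textit{The following curves are supple, so that Theorem A applies to any two of them:}
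\begin{enumerate}
\item \textit{if $k$ has characteristic $p$: all non-proper curves;}
\item \textit{if $k$ has mixed characteristic: curves with a non-constant bounded function, curves with non-empty boundary, and curves with at least one cusp that is an annulus of finite length;}
\item \textit{if $k=\C_p$: curves with a non-constant morphism to a hyperbolic algebraic curve, and all curves of finite genus with non-abelian tempered group.}
\end{enumerate}

For these curves the reconstruction of the skeleton thus becomes a reconstruction of the whole curve, and no hyperbolicity is needed. For instance, in characteristic $p$ the group $\mathrm{Out}(\pit(\A^{1,\an}_k))$ consists of the maps $t\mapsto a\sigma(t)+b$, where $a\in k^\times$, $b\in k$, and $\sigma$ is an automorphism of the topological field $k$. Gaulhiac's question also receives a positive answer in characteristic $p$ (Corollary \ref{vicinal}).

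Some restrictions are unavoidable. In residue characteristic $0$ all annuli have the same group. The group of a proper curve defined over $\overline{\mathbb F}_p$ does not depend on $k$. In mixed characteristic the group of an algebraic curve is unchanged by extension of the ground field \cite{Lep1}. On the other hand, we have not been able to decide whether ``of finite genus'' can be dropped from (3). The end of the text lists the curves that remain open.

\medskip
Section 1 gathers the facts we use about curves, and Section 2 studies wild torsors on a disc. Section 3 proves Theorem A. The topological space is recovered from maximal compact subgroups, following the strategy of Mochizuki and Lepage. We then use the radius of the disc on which a wild torsor splits, a tool introduced into the subject by Lepage. It yields a nearly additive map between rings of functions, and a limiting argument turns this map into an isomorphism of rings. Section 4 proves Theorem C and Proposition B.

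\section{Analytic curves and their coverings}

\subsection{Curves}

Affinoid domains are strictly affinoid, and closed discs have radius in $|k^\times|$. The \emph{top} of a closed disc is its Gauss point. An \emph{arc} is a subset homeomorphic to $[0,1]$. For $S\subset X$ we write $S_{[2]}$ for its set of points of type $2$, and $|f|_S$ for the supremum of $|f|$ on $S$. The letter $\ell$ denotes an odd prime different from the residue characteristics under consideration.

We use the following standard facts; see \cite{Ber1,Ber2,Duc} and the summary in \cite[\S\S2--3]{Gau1}.

\begin{itemize}
\item[(F1)] A curve $X$ has triangulations containing any given finite subset of $X_{[2]}$. Its topological fundamental group is free, and its universal covering $X^\infty$ is uniquely arcwise connected. Points of type $2$ are dense in every arc. The components of the complements of finite subsets of $X_{[2]}$ form a basis of the topology.

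Points of type $1$ or $4$ have one branch, and points of type $3$ have two. The branches at $x\in X_{[2]}$ are the closed points of a dense open subset of the residue curve $\mathscr C_x$. Such an $x$ has a basis of open neighbourhoods $V$ for which $V\setminus\{x\}$ is a disjoint union of discs and finitely many annuli, one for each branch.

\item[(F2)] A compact curve is either projective or affinoid. In the second case it is the complement of finitely many open discs in a projective curve \cite{FM}. With (F1), it follows that the connected affinoid domains $U\ne X$ are exactly the compact connected subsets whose topological boundary is a non-empty finite subset of $X_{[2]}$ and which omit only finitely many branches at each point of that boundary.

\item[(F3)] Finite étale coverings of the germ $(X,x)$ are equivalent to finite étale $\HC(x)$-algebras \cite[3.4.1]{Ber2}. Arcs lift along finite étale coverings. In a Galois covering, the stabiliser of a point $y$ above $x$ is $\Gal(\HC(y)/\HC(x))$. By ramification theory it is trivial in type $1$, a $p$-group in type $4$, and solvable in type $3$. The stabiliser of a branch at a point of type $2$ is also solvable.

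\item[(F4)] A Galois covering of degree prime to $p$ is trivial over a disc, and is a union of Kummer coverings over an annulus \cite[6.3.2, 6.3.5]{Ber2}. A possibly ramified Galois covering of $\mathscr C_x$ of degree prime to $p$ lifts to a covering of the germ $(X,x)$. The monodromy of the lift along a branch is the inertia at the corresponding point of $\mathscr C_x$ \cite[4.3.13]{Duc}.

\item[(F5)] Let $Z$ be a projective curve. Removing one open disc does not change $\HH^1(Z,\Z/\ell)$. If $Z$ has genus at least $2$, each edge of $S^\an(Z)$ has monodromy of order divisible by $\ell$ in some finite étale Galois covering of degree prime to $p$ \cite[\S2]{Moc}. In that case, for any finite morphism of curves $Z'\to Z$, the preimage of $S^\an(Z)$ lies in $S^\an(Z')$.
\end{itemize}

We shall also need two elementary remarks.

\begin{lem}\label{rigid}
\begin{enumerate}
\item A field endomorphism $\mu$ of $k$ that is given near $0$ by a convergent power series with non-zero linear term is the identity. Consequently an isomorphism $(k_1,X_1)\iso(k_2,X_2)$ is determined by its effect on points.
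\item An invertible function on a closed disc that has $p^n$-th roots for all $n$ is constant. If $x$ has type $4$, then $\HC(x)$ is not separably closed.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\mu(a)=\mu(at)/\mu(t)$, which tends to $a$ as $t\to0$. Suppose an automorphism of $(k,X)$ with field component $\sigma$ fixes every point. It carries a function $h$ to $\sigma\circ h$, and local parameters to local parameters. So $\sigma$ is the identity, and hence so is the automorphism.

(2) For a derivation of norm at most $C$, the equality $a=b^{p^n}$ gives $|a'/a|\le C|p|^n$. This proves the first claim. At a point $x$ of type $4$ in a disc, $d/dT$ is bounded on $\HC(x)$ by the inverse of the radius of $x$. So $T$ does not have all $p^n$-th roots in $\HC(x)$. But a separably closed, complete, non-trivially valued field is algebraically closed.
\end{proof}

\subsection{The tempered fundamental group}

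Let $\Pi=\pit(X)$. By \cite[III.1.4.5, III.2.1.5, III.2.1.6]{And}, we have $\Pi=\varprojlim\Gal(Y^\infty/X)$, where $Y$ runs over the pointed finite étale Galois coverings. Moreover $\Pi$ injects into its profinite completion $\pia(X)$. Open subgroups $N$ correspond to pointed connected tempered coverings $X_N$, and $\Gal(X_N/X)=\Pi/N$ when $N$ is normal. If $N$ has finite index, then $N=\pit(X_N)$.

A Galois covering with torsion-free group is topological \cite[III.2.1.9]{And}. So $Y^\infty$ corresponds to the smallest open normal subgroup of $\pit(Y)$ with torsion-free quotient.

Let $\widetilde X$ be the set $\varprojlim X_N$. It surjects onto $X$ because all fibre functors are isomorphic \cite[2.9]{dJ}. For $\tilde x=(x_N)\in\widetilde X$, the stabiliser $D_{\tilde x}\subset\Pi$ is the limit of the finite groups $\Gal(\HC(x_N)/\HC(x))$, with $N$ normal. It is compact, and it is the image of the absolute Galois group of $\HC(x)$. Since a filtered limit of non-empty finite sets is non-empty, $\widetilde X/N=X_N$.

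\subsection{A covering supported on a path}

Let $E$ be the Heisenberg group of order $\ell^3$, and $E_0$ its centre. A \emph{half-line} is a closed subset homeomorphic to $[0,\infty)$.

\begin{lem}\label{path}
Let $\gamma$ be an arc or a half-line in a curve $Y$, all of whose endpoints have positive genus. There is a connected $E$-torsor $Y'\to Y$ that is trivial over $Y\setminus\gamma$ and in which $E_0$ fixes every point above $\gamma$.
\end{lem}

\begin{proof}
Cut $\gamma$ into skeleta of open annuli by a closed discrete set of points $w$ of type $2$, including the endpoints.

Let $w$ be an endpoint, and $b$ the branch of $\gamma$ at $w$. Every generator of $E_0$ is the commutator of two generators of $E$. By Grothendieck's presentation of the prime-to-$p$ fundamental group, $\mathscr C_w\setminus\{b\}$ therefore has a connected $E$-covering whose monodromy at $b$ is any prescribed generator of $E_0$. At an intermediate point $w$, the same presentation gives an $E_0$-covering of $\mathscr C_w$ ramified exactly at the two branches of $\gamma$, with prescribed mutually inverse monodromies. We induce it to $E$.

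By (F4) these coverings lift to neighbourhoods of the points $w$, and the lifts are trivial off $\gamma$. Choose the monodromies so that they match along each annulus. The lifts then glue with Kummer coverings of the annuli, and with the trivial torsor on $Y\setminus\gamma$. The result is connected, since it has a single point above an endpoint.
\end{proof}

\subsection{Supple curves}

\begin{defi}
For $x\in X$, let $K_x$ be the union, in a separable closure of $\HC(x)$, of the fields $\HC(y)$, where $y$ lies above $x$ in a finite étale Galois covering of $X$. The curve $X$ is \emph{supple} if every $K_x$ is separably closed.
\end{defi}

Since $D_{\tilde x}=\Gal(K_x/\HC(x))$, this agrees with the definition in the introduction.

\begin{lem}\label{supple}
\begin{enumerate}
\item A curve with a non-constant morphism to a supple curve is supple. A curve with a supple finite étale covering is supple.
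\item If $X$ is supple and $x\in X_{[2]}$, then the points above $x$ have positive genus in every sufficiently large finite étale Galois covering.
\item If $X$ is supple and $U\subset X$ is a connected affinoid domain, then $\pia(U)\to\pia(X)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $f:X\to X'$ is non-constant, then $\HC(x)$ is finite over $\HC(f(x))$. When $X'$ is supple, the absolute Galois group of $\HC(x)$ thus injects into $\pia(X')$, and this map factors through $\pia(X)$. For the second claim, note that $K_y=K_x$ when $y$ lies above $x$ in a finite étale covering.

(2) Lift to $\HC(x)$ a separable covering of $\mathscr C_x$ of positive genus. The genus does not decrease in finite extensions.

(3) Let $Z\to U$ be finite étale. We must dominate $Z$ by part of a global covering. By suppleness and (F3), each $x\in U$ has a neighbourhood above which $Z$ splits after pull-back to some finite étale Galois covering of $X$. By compactness, one covering $Y$ works for all $x$. Let $V$ be a component of the preimage of $U$ in $Y$. Then $Z\times_UV\to V$ is a topological covering. A triangulation adapted to $V$ shows that $\pi_1^{\mathrm{top}}(V)$ is a free factor of $\pi_1^{\mathrm{top}}(Y)$. So $Z\times_UV$ extends to a finite topological covering of $Y$.
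\end{proof}

\section{Wild torsors on a disc}

In this section $D$ is the closed unit disc with coordinate $T$, and $D(y,r)$ is the closed subdisc with centre $y$ and radius $r$.

\subsection{Characteristic $p$: level and conductor}

Put $\wp h=h^p-h$. For $U$ affinoid, $\HH^1(U,\Z/p)=\OO(U)/\wp\OO(U)$, and we write $[f]$ for the class of $f$. The \emph{level} of a class $\xi$ on a closed disc $B$ is
\[
\lambda(\xi,B)=\inf\{\max(1,|f|_B)\;:\;f\in\OO(B),\ [f]=\xi|_B\}.
\]
It satisfies the ultrametric inequality in $\xi$. If $\xi|_B\neq0$ and $Z\to B$ is the associated torsor, we define the \emph{conductor} $m(\xi,B)$ by
\[
\dim\HH^1(Z,\Z/\ell)=(p-1)(m(\xi,B)-1).
\]
It depends only on the group $\pia(B)$ and its character $\xi$. Part (2) below is a case of the Grothendieck--Ogg--Shafarevich formula for rigid curves \cite{Hub}; we include a direct proof.

\begin{lem}\label{AS}
Let $y\in D(k)$. Every $\xi\in\HH^1(D,\Z/p)$ is represented by a polynomial $f=\sum_{p\nmid n}b_n(T-y)^n$. Put $|f|_r=\max|b_n|r^n$.
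\begin{enumerate}
\item The class $\xi$ is trivial on $D(y,r)$ if and only if $|f|_r<1$. Its level there is $\max(1,|f|_r)$.
\item If $|f|_r\ge1$, the conductor on $D(y,r)$ is the largest $m$ such that $|b_m|r^m=|f|_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants and functions of norm $<1$ have trivial class, and $[h^p]=[h]$. This gives the representative. For the rest we may assume $y=0$, $r=1$ and $|f|_1\ge1$. Let $m$ be the largest index of a coefficient of maximal absolute value.

(1) If $|\wp h|_D\ge1$, the largest index of a maximal coefficient of $\wp h$ is divisible by $p$. Since $p\nmid m$, we cannot have $|f+\wp h|_D<|f|_D$.

(2) Write $F=f/b_m=P+e$, with $P\in k^\circ[T]$ monic of degree $m$ and $|e|_D=\varepsilon<1$. As $p\nmid m$, Weierstrass division gives $e=P'h+Q$, with $\deg Q<m-1$ and $|h|_D,|Q|_D\le\varepsilon$. Then $|F(T-h)-P-Q|_D\le\varepsilon^2$. Iterating, we find an automorphism of $D$ that turns $f$ into a polynomial of degree $m$ whose leading coefficient $b_m$ is maximal.

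The projective curve $z^p-z=f(T)$ then has genus $(p-1)(m-1)/2$. On $\{|T|>1\}$ we can write $f=b_mS^m$ for a coordinate $S$. The preimage of this region is
\[
b_mS^m=z^p(1-z^{1-p}),\qquad |z|>|b_m|^{1/p}.
\]
This is a connected Kummer covering of a punctured disc in the variable $z$. Adding the point at infinity makes it an open disc, whose complement is $Z$. We conclude by (F5).
\end{proof}

Suppose $\xi\ne0$, and let $r_y$ be the smallest radius for which $\xi$ is non-trivial on $D(y,r_y)$. The lemma shows that the conductor is a step function of the radius, and that
\begin{equation}\label{integral}
\log\lambda(\xi,D(y,r))=\int_{r_y}^r m(\xi,D(y,\rho))\,d\log\rho\qquad(r\ge r_y).
\end{equation}

\subsection{Mixed characteristic: the Hodge--Tate form}

For a curve $U$, let $\kappa:\OO(U)^\times\to\HH^1(U,\Z_p(1))$ be the Kummer map. There is a $\Z_p$-linear \emph{Hodge--Tate map}
\[
\omega:\HH^1(U,\Z_p(1))\longrightarrow\Omega^1(U),
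\]
functorial in $U$, with $\omega(\kappa(a))=da/a$ \cite[3.23, 3.24]{Sch}. If $U$ is projective, its image spans $\Omega^1(U)$ over $k$ \cite[3.20]{Sch}. The next lemma is essentially contained in \cite{Lep3}.

\begin{lem}\label{HT}
Let $\xi\in\HH^1(D,\Z_p(1))$. There is $a\in1+Tk^\circ[[T]]$ such that $\xi=\kappa(a)$ on $D(0,r)$ for all $r<1$. Put $w=|(\omega(\xi)/dT)(0)|$, so that $w=|a'(0)|\le1$. For $r<1$ and $n\ge1$:
\begin{enumerate}
\item if $\xi\bmod p^n$ is trivial on $D(0,r)$, then $wr<|p|^n$;
\item if $\max(wr,r^2)\le|p|^{n+2}$, then $\xi\bmod p^n$ is trivial on $D(0,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\mathrm{Pic}(D)=0$, the class $\xi\bmod p^n$ is that of a unit $a_n$ with $a_n(0)=1$. We have $a_{n+1}=a_nb_n^{p^n}$ for a unit $b_n$ with $b_n(0)=1$. On $D(0,r)$ we have $|b_j-1|\le r$, so the products $\prod_{j\ge n}b_j^{p^{j-n}}$ converge there. Hence $a=\lim a_n$ exists and $a/a_n$ is a $p^n$-th power.

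If $a=b^{p^n}$ on $D(0,r)$ with $b(0)=1$, then $|b'(0)|r<1$, which gives (1). Under the hypothesis of (2), $|a-1|\le|p|^{n+2}$ on $D(0,r)$, so the binomial series for $a^{1/p^n}$ converges.
\end{proof}

\section{Anabelian geometry of supple curves}

In this section $X_1$ and $X_2$ are supple curves, $\Pi_i=\pit(X_i)$, and $\varphi:\Pi_1\iso\Pi_2$ is an isomorphism of topological groups. We say that the coverings $X_{1,N}$ and $X_{2,\varphi(N)}$ \emph{correspond}. By \S1.2, if finite coverings $Y_1$ and $Y_2$ correspond, then so do $Y_1^\infty$ and $Y_2^\infty$.

\subsection{Reconstruction of the topological space}

\begin{lem}\label{type2}
If $X$ is supple, $\tilde x\mapsto D_{\tilde x}$ is a bijection from $\widetilde X_{[2]}$ onto the set of maximal compact subgroups of $\pit(X)$ that are not prosolvable.
\end{lem}

\begin{proof}
Let $H$ be compact and not prosolvable. For all large $Y$, its image in $\Gal(Y^\infty/X)$ is finite and not solvable. It fixes a point of $Y^\infty$, because the convex hull of an orbit is a finite tree. By (F3) this point has type $2$. It is unique: otherwise $H$ would fix an arc pointwise, and hence a branch at a point of type $2$. So $H$ fixes exactly one point of $\widetilde X$, and that point has type $2$.

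It remains to see that $D_{\tilde x}$ is not prosolvable when $x$ has type $2$. By suppleness it surjects onto the absolute Galois group of $\tilde k(\mathscr C_x)$. This field is Hilbertian, so every symmetric group is a quotient.
\end{proof}

We obtain a unique $\varphi$-equivariant bijection $\widetilde X_{1,[2]}\to\widetilde X_{2,[2]}$. It induces compatible bijections $W_{1,[2]}\to W_{2,[2]}$ for all corresponding coverings $W_1,W_2$. We denote all these maps by $\alpha$.

\begin{prop}\label{homeo}
For corresponding finite coverings $Y_1,Y_2$, the map $\alpha$ extends to a homeomorphism $Y_1\to Y_2$. These homeomorphisms are compatible with each other and with the group actions, and they preserve the types of points.
\end{prop}

\begin{proof}
Finite coverings of supple curves are supple, so it is enough to construct the extension for $X_1$ and $X_2$.

\emph{Step 1. If $\gamma\subset X_1$ is an arc with endpoints of type $2$, then $\alpha(\gamma_{[2]})=S_{[2]}$ for an arcwise connected set $S\subset X_2$.}

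By Lemma \ref{supple}, $\gamma$ lifts to an arc with endpoints of positive genus in some finite covering $Y_1$. Let $Y_1'\to Y_1$ be the torsor that Lemma \ref{path} attaches to this lift. Lift a generator of $E_0$ to an element $h\in\Gal(Y_1'^\infty/Y_1)$ that fixes a point above an endpoint. By uniqueness of path lifting, $h$ fixes a whole lift of $\gamma$. It fixes nothing above $X_1\setminus\gamma$. So its fixed locus has image exactly $\gamma$ in $X_1$.

The element $\varphi(h)$ has finite order and acts on the tree $Y_2'^\infty$, so its fixed locus is arcwise connected. Let $S$ be the image of that locus in $X_2$. Equivariance gives $S_{[2]}=\alpha(\gamma_{[2]})$.

\emph{Step 2. Points of type $3$.} By Step 1, the images of the endpoints of $\gamma$ are joined by an arc $\gamma'$ with $\gamma'_{[2]}\subset\alpha(\gamma_{[2]})$. Applying the same fact to $\alpha^{-1}$ and $\gamma'$ gives an arc inside $\gamma$ with the same endpoints, which must be $\gamma$. Hence $\alpha(\gamma_{[2]})=\gamma'_{[2]}$. Applied to subarcs, this shows that $\alpha$ is monotone on $\gamma_{[2]}$, so it extends to a homeomorphism $\gamma\to\gamma'$.

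Each point of type $3$ is interior to such an arc, and two such arcs agree near it. So $\alpha$ extends bijectively to the points of type $3$.

\emph{Step 3. Points of type $1$ and $4$.} Let $x$ be such a point, and $[w,x]$ an arc with $w$ of type $2$. The image of $[w,x)$ is an injective path in $X_2$. It meets the boundary of a basic open set only finitely often. So it either converges or is a half-line.

Suppose it is a half-line. Lemmas \ref{supple} and \ref{path} give a finite Galois covering of $X_2$ in which all stabilisers above this half-line have order divisible by $\ell$. The same then holds above $[w,x)_{[2]}$ in the corresponding covering of $X_1$. But the stabilisers above a neighbourhood of $x$ are contained in those above $x$, whose order is prime to $\ell$ by (F3). This is a contradiction.

So the path converges, and we define $\alpha(x)$ to be its limit. By Step 2 applied to $\alpha^{-1}$, the limit has type $1$ or $4$.

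\emph{Step 4. Conclusion.} By symmetry $\alpha$ is a bijection, and both $\alpha$ and $\alpha^{-1}$ map arcs to arcs. So for each finite $F\subset X_{1,[2]}$, it matches the components of $X_1\setminus F$ with those of $X_2\setminus\alpha(F)$. By (F1) it is a homeomorphism. Compatibility and equivariance follow by density. Finally, by suppleness and Lemma \ref{rigid}, a point of type $1$ or $4$ has type $1$ if and only if all stabilisers above it are trivial.
\end{proof}

\subsection{Affinoid domains and discs}

Let $U_1\ne X_1$ be a connected affinoid domain. By (F2), so is $U_2=\alpha(U_1)$. The image of $\pia(U_i)$ in the group of a finite Galois covering is the stabiliser of a component of the preimage of $U_i$. Proposition \ref{homeo} and Lemma \ref{supple}(3) therefore show that $\varphi$ induces an outer isomorphism
\[
\pia(U_1)\iso\pia(U_2),
\]
compatible with inclusions of affinoid domains. We write $\Phi$ for the resulting isomorphisms $\HH^1(U_1,M)\iso\HH^1(U_2,M)$, where $M=\Z/n$ or $\Z_p$.

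Every point of $X_1$ has such a neighbourhood $U_1$, small enough that each $A_i=\OO(U_i)$ contains a function $T_i$ whose differential generates $\Omega^1(U_i)$. \emph{We fix such $U_i$ and $T_i$ until the end of \S3.4.} For $f\in A_i$ we write $f'=df/dT_i$.

The implicit function theorem applies with a uniform radius on an affinoid. After scaling $T_i$, we may thus assume that every $y\in U_i(k_i)$ has an open neighbourhood in $U_i$ that $T_i$ maps isomorphically onto the open disc of centre $T_i(y)$ and radius $2$. For $r\le1$, let $D_i(y,r)$ be the closed disc of radius $r$ about $y$ in this neighbourhood. Cauchy's estimate gives $|f'|_{U_i}\le|f|_{U_i}$.

\begin{lem}\label{nest}
Let $B_1=D_1(y,r)$ and $B_2=D_2(\alpha y,r')$. Either $B_2\subset\alpha(B_1)$, or $\alpha(B_1)$ is a closed subdisc of $B_2$. In the second case $\alpha$ matches the closed subdiscs of $B_1$ with those of $\alpha(B_1)$. If some class $\xi$ on $U_1$ is non-trivial on $B_1$ while $\Phi\xi$ is trivial on $B_2$, then $B_2\subset\alpha(B_1)$.
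\end{lem}

\begin{proof}
A disc $D_i(\cdot,\cdot)$ with top $e$ is the complement of the component of $X_i\setminus\{e\}$ that contains $X_i\setminus U_i$. Let $e$ be the top of $B_1$. If $\alpha(e)\in B_2$, this description identifies $\alpha(B_1)$ with the subdisc of $B_2$ with top $\alpha(e)$, and likewise for subdiscs. Otherwise the connected set $B_2$ meets $\alpha(B_1)$ and avoids its boundary, so it lies in $\alpha(B_1)$. The last claim follows because $\Phi$ commutes with restriction.
\end{proof}

\begin{coro}
The fields $k_1$ and $k_2$ have the same characteristic and the same residue characteristic.
\end{coro}

\begin{proof}
By continuity and the lemma, $\alpha$ maps some closed disc $B_1$ onto a closed disc $B_2$, matching subdiscs. The residue characteristic of $k_i$ is the only prime $p$ with $\HH^1(B_i,\Z/p)\ne0$. In characteristic $p$, restriction of $\HH^1(B_i,\Z/p)$ to any subdisc is non-zero, by Lemma \ref{AS}. In characteristic $0$ it vanishes for small subdiscs, by Lemma \ref{HT}.
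\end{proof}

\subsection{Transport of derivatives}

The constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend only on $\varphi$, the $U_i$ and the $T_i$. In particular they do not depend on the point $y$.

\begin{prop}\label{transport}
There exist a radius $r_0\le1$, a map $L:A_1\to A_2$, and a function $s$ from $U_1(k_1)$ to a compact subset of $\R_{>0}$ that is constant on each $D_1(y,r_0)$, with the following properties. Write
\[
|a|_y=|a|^{s(y)}\quad(a\in k_1),\qquad\|f\|_y=\max(1,|f|_{U_1})^{s(y)}\quad(f\in A_1).
\]
Then for all $y\in U_1(k_1)$ and $f,g\in A_1$:
\begin{itemize}
\item[(a)] for $r\le r_0$ we have $\alpha(D_1(y,r))=D_2(\alpha y,r')$ with $r'\asymp r^{s(y)}$;
\item[(b)] $|(L(f+g)-Lf-Lg)(\alpha y)|\ll\max(\|f\|_y,\|g\|_y)^{1/2}$;
\item[(c)] $\max\big(|Lf(\alpha y)|,\|f\|_y^{1/2}\big)\asymp\max\big(|f'(y)|_y,\|f\|_y^{1/2}\big)$;
\item[(d)] in characteristic $2$, $Lf$ is a square in $A_2$.
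\end{itemize}
\end{prop}

\subsubsection{Proof in mixed characteristic}

Normalise the absolute values so that $|p|$ is the same in both fields, and take $s=1$. Identify $\Z_p(1)$ with $\Z_p$ on each side.

Choose $e\in k_1^\times$ with $|eT_1|_{U_1}<1$, and put $\xi=\kappa(1+eT_1)$. Given $r<1$, let $n$ be the least integer with $|p|^n\le|e|r$. By Lemma \ref{HT}, $\xi\bmod p^n$ is non-trivial on $D_1(y,r)$, while $\Phi\xi\bmod p^n$ is trivial on $D_2(\alpha y,|p|^{n+2})$. Lemma \ref{nest} gives
\[
\alpha(D_1(y,r))\supset D_2(\alpha y,|p|^{n+2}),\qquad |p|^{n+2}\asymp r.
\]
Together with the symmetric statement, this proves (a).

Now let $\xi\in\HH^1(U_1,\Z_p(1))$ be arbitrary. Put $w_1=|(\omega(\xi)/dT_1)(y)|$ and $w_2=|(\omega(\Phi\xi)/dT_2)(\alpha y)|$. Take $w\in|k_1^\times|$ with $w\ge w_1$. For large $n$, Lemma \ref{HT}(2) shows that $\xi\bmod p^n$ is trivial on $D_1(y,|p|^{n+2}/w)$. By (a) and Lemma \ref{HT}(1), $w_2\ll w$. Hence $w_2\ll w_1$, and $w_1\asymp w_2$ by symmetry. Define
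\[
Lf=p^{-n}\,\omega\big(\Phi\kappa(\exp p^nf)\big)/dT_2\qquad(n\text{ large}).
\]
This does not depend on $n$, is additive in $f$, and satisfies $|Lf(\alpha y)|\asymp|f'(y)|$. So (b) and (c) hold. \qed

\subsubsection{Proof in characteristic $p$}

We first recover the metric on a single disc.

\begin{lem}\label{metric}
Suppose that $\alpha$ maps a closed disc $B_1$ onto a closed disc $B_2$, matching subdiscs. Identify both with unit discs. There is $s>0$ such that $\alpha$ maps every subdisc $B$ of radius $r$ to a subdisc of radius $r^s$, and $\lambda(\Phi\xi,\alpha B)=\lambda(\xi,B)^s$ for every $\xi\in\HH^1(B_1,\Z/p)$.
\end{lem}

\begin{proof}
The map $\Phi$ preserves triviality and conductors on corresponding subdiscs. Let $\psi_y(t)$ be the logarithm of the radius of $\alpha(D(y,e^t))$. It is an increasing bijection between dense subsets of $(-\infty,0]$, so it extends to a homeomorphism of this interval.

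Take $\xi=[cT]$ with $|c|=e^{-t}>1$. About any centre $y$, it becomes non-trivial at radius $e^t$ and has conductor $1$ from there on. Formula \eqref{integral} for $\Phi\xi$ gives $\log\lambda(\Phi\xi,B_2)=-\psi_y(t)$. Hence $\psi=\psi_y$ does not depend on $y$.

Next let $t_1<t\le0$ lie in $\log|k_1^\times|$, and put $t_0=(t_1+pt)/(p+1)$. Choose $c$ and $y$ with $|c|=e^{-(p+1)t_0}$ and $|y|=e^t$, and take $\xi=[cT^{p+1}]$. About the centre $0$, this class becomes non-trivial at radius $e^{t_0}$ and has conductor $p+1$. About the centre $y$ it is represented by
\[
\big(cy^p+(cy)^{1/p}\big)(T-y)+c(T-y)^{p+1}.
\]
Since $|cy^{p+1}|>1$, the first coefficient has absolute value $|cy^p|=e^{-t_1}$. So about $y$ the class becomes non-trivial at radius $e^{t_1}$, and has conductor $1$ from there for all radii less than $e^t$.

The discs $D(0,e^t)$ and $D(y,e^t)$ are equal. Computing the level of $\Phi\xi$ on their image by \eqref{integral}, from each of the two centres, gives
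\[
(p+1)\big(\psi(t)-\psi(t_0)\big)=\psi(t)-\psi(t_1),
\quad\text{that is,}\quad
\psi\Big(\frac{t_1+pt}{p+1}\Big)=\frac{\psi(t_1)+p\psi(t)}{p+1}.
\]
A continuous function with this property is affine, so $\psi(t)=st$. The claim on levels now follows from \eqref{integral}.
\end{proof}

\emph{Proof of (a).} Let $|c|=1/r\ge1$, and write $\Phi[cT_1]=[g]$ with $g\in A_2$. The class $[cT_1]$ is non-trivial on every $D_1(y,r)$. The class $[g]$ is trivial on every $D_2(z,r')$ with $r'|g|_{U_2}<1$. By Lemma \ref{nest}, for each $r$ there is thus an $r'$ such that $\alpha(D_1(y,r))\supset D_2(\alpha y,r')$ \emph{for all $y$}. The same holds for $\alpha^{-1}$.

We can therefore choose $r_0$ and $\rho_0>0$ such that, for all $y$,
\[
B_y:=\alpha(D_1(y,r_0))=D_2(\alpha y,\rho(y))\qquad\text{with }\rho_0\le\rho(y)\le1.
\]
By Lemma \ref{metric}, the image of $D_1(y,r)$ has radius $\rho(y)(r/r_0)^{s(y)}$ for $r\le r_0$, where $s$ is constant on $D_1(y,r_0)$. Likewise we can choose $r_1<r_0$ and $\rho_1>0$ such that the image of every $D_1(y,r_1)$ has radius between $\rho_1$ and $\rho_0/2$. Then $\rho_1\le(r_1/r_0)^{s(y)}\le1/2$. So $s$ takes its values in a compact subset of $\R_{>0}$, and (a) follows.

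\medskip
\emph{Construction of $L$.} Since $dT_2$ generates $\Omega^1$, every function $u$ on $U_2$ or on $B_y$ is uniquely of the form $\sum_{i=0}^{p-1}u_i^pT_2^i$. Put $\pi u=u_0$. The operator $\pi$ is additive, commutes with restriction, and satisfies $\pi(h^p)=h$.

On $B_y$ we can also write $u=\sum_{i<p}w_i^p(T_2-a)^i$, where $a=T_2(\alpha y)$ and $|w_i|_{B_y}^p\le\rho_0^{-i}|u|_{B_y}$. Then $\pi u=\sum w_i(-a)^{i/p}$. So $|\pi u|_{B_y}\le C|u|_{B_y}^{1/p}$ for a constant $C\ge1$, and
\begin{equation}\label{pi}
|\pi^ju|_{B_y}\le C^2|u|_{B_y}^{1/p^j}\qquad(j\ge0).
\end{equation}
For each $f\in A_1$, choose $G\in A_2$ with $[G]=\Phi[f]$, and an integer $J$ with $|G|_{U_2}^{1/p^J}\le2$. Put
\[
Lf=\sum_{j=0}^J(\pi^jG)'.
\]
In characteristic $2$ we have $u'=u_1^2$, which gives (d).

We claim that \emph{every} representative $G_y\in\OO(B_y)$ of $\Phi[f]|_{B_y}$ satisfies
\begin{equation}\label{local}
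|Lf-G_y'|_{B_y}\ll\max(1,|G_y|_{B_y})^{1/p}.
\end{equation}
Write $G=G_y+\wp h$ on $B_y$, and take $J'\ge J$ with $|h|_{B_y}^{1/p^{J'}}\le2$. The sum $\sum_{j=0}^{J'}\pi^j\wp h$ telescopes to $h^p-\pi^{J'}h$. Hence
\[
Lf-G_y'=\sum_{j=1}^{J'}(\pi^jG_y)'-(\pi^{J'}h)'-\sum_{J<j\le J'}(\pi^jG)'.
\]
Now \eqref{local} follows from \eqref{pi} and Cauchy's estimate.

\medskip
\emph{Proof of (b).} By Lemma \ref{metric}, $\Phi[f]$ has level at most $\|f\|_y$ on $B_y$. By Lemma \ref{AS} we can choose $G_y$ with $|G_y|_{B_y}\le\|f\|_y$. Make such a choice for $f$ and for $g$, and use the sum for $f+g$. Three applications of \eqref{local} give (b).

\medskip
\emph{Proof of (c).} Keep this choice of $G_y$. Put $M=\max(1,|f|_{U_1})$ and $R=M^{s(y)}=\|f\|_y$. The discs $D_1(y,r_0M^{-1/2})$ and $D_2(\alpha y,\rho(y)R^{-1/2})$ correspond. On them, the terms of degree at least $2$ in the Taylor series of $f$ and of $G_y$ have norm at most $1$. So the levels of $[f]$ and $[G_y]$ on these discs are
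\[
\max\big(1,r_0|f'(y)|M^{-1/2}\big)\quad\text{and}\quad\max\big(1,\rho(y)|G_y'(\alpha y)|R^{-1/2}\big).
\]
By Lemma \ref{metric} the second is the $s(y)$-th power of the first. Thus
\[
\max(|G_y'(\alpha y)|,R^{1/2})\asymp\max(|f'(y)|_y,R^{1/2}).
\]
By \eqref{local} we may replace $G_y'$ with $Lf$. This completes the proof of Proposition \ref{transport}. \qed

\subsection{Reconstruction of the field and of the functions}

We now treat all characteristics together. The map $L$ knows only about addition. Multiplication appears when $L$ is applied to a function that vanishes at a point.

\begin{prop}\label{ring}
There is an isomorphism of topological fields $\sigma:k_1\iso k_2$ such that $h\mapsto\sigma\circ h\circ\alpha^{-1}$, read on rigid points, is an isomorphism $A_1\iso A_2$.
\end{prop}

\begin{proof}
For $y\in U_1(k_1)$ and $c\in k_1$, put
\[
\tau_y(c)=L(cT_1)(\alpha y),\qquad R=|c|_y.
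\]
As $|c|\to\infty$, $R$ tends to infinity uniformly in $y$. By (c), $|\tau_y(c)|\asymp R$ for large $R$. Applying (b) and (c) to the decomposition $cf=cf'(y)T_1+c(f-f'(y)T_1)$ gives
\begin{equation}\label{eval}
L(cf)(\alpha y)=\tau_y(cf'(y))+O(R^{1/2})\qquad(R\ge1).
\end{equation}
Here the constant also depends on a bound for $|f|_{U_1}$. Note too that, by (a) and (c), $|Lf|\ll\|f\|_y$ on the disc $\alpha(D_1(y,r_0))$, whose radius is $\asymp1$.

\medskip
\emph{Step 1. The ratio $Q_y(a,c)=\tau_y(ac)/\tau_y(c)$ converges as $|c|\to\infty$, uniformly in $y$ and in $a\in k_1^\circ$.}

Let $q=2$ in characteristic $2$, and $q=1$ otherwise. Fix $y$, and put $t=T_1-T_1(y)$ and $f=t^{q+1}/(q+1)$. Then $f'=t^q$, and $|f|_{U_1}$ is bounded independently of $y$. For $|u|\le r_0$, let $y_u\in D_1(y,r_0)$ be the point where $t=u$. Put
\[
v=T_2(\alpha y_u)-T_2(\alpha y),\qquad\varepsilon=|u|_y.
\]
By (a), $|v|\asymp\varepsilon$.

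Expand $L(cf)$ as a Taylor series at $\alpha y$. By (c), its constant term is $O(R^{1/2})$. By (d), it has no linear term when $q=2$. If $\beta(c)$ is the coefficient of degree $q$, Cauchy's estimates give
\[
L(cf)(\alpha y_u)=\beta(c)v^q+O(R^{1/2}+R\varepsilon^{q+1}).
\]
By \eqref{eval} at $y_u$, the left side is $\tau_{y_u}(cu^q)+O(R^{1/2})$. Cauchy's estimates for $L(cu^qT_1)$ give $\tau_{y_u}(cu^q)=\tau_y(cu^q)+O(1+R\varepsilon^{q+1})$. Therefore
\begin{equation}\label{sep}
\tau_y(cu^q)=\beta(c)v^q+O(R^{1/2}+R\varepsilon^{q+1}).
\end{equation}
In this formula $\beta(c)$ does not depend on $u$, and $v$ does not depend on $c$.

Let $R$ be large, and let $c'\in k_1$ satisfy $R^{3/4}\le|c'|_y\le R^{7/8}$. Write $c'=cu^q$. Then $R^{-1/4}\le\varepsilon^q\le R^{-1/8}$, so the error in \eqref{sep} is $O(R^{-1/16})$ times the size of the left side. For $|a|=1$, divide \eqref{sep} for $ac$ by \eqref{sep} for $c$:
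\[
Q_y(a,c')=\frac{\beta(ac)}{\beta(c)}+O(R^{-1/16}).
\]
So $Q_y(a,c')$ varies by $O(R^{-1/16})$ while $|c'|_y$ ranges over $[R^{3/4},R^{7/8}]$. The interval attached to $R^{7/6}$ begins where this one ends. By the ultrametric inequality, $Q_y(a,c')$ varies by $O(R^{-1/16})$ over the whole range $|c'|_y\ge R^{3/4}$. This proves Step 1 for $|a|=1$.

Every element of $k_1^\circ$ is a sum of two elements of absolute value $1$. By (b),
\begin{equation}\label{add}
Q_y(a+b,c)=Q_y(a,c)+Q_y(b,c)+O(R^{-1/2})\qquad(a,b\in k_1^\circ).
\end{equation}
The general case follows.

\medskip
\emph{Step 2. The limit $\sigma_y(a)$ extends to a field homomorphism $k_1\to k_2$ with $|\sigma_y(a)|=|a|_y$.}

It is additive by \eqref{add}, and $\sigma_y(1)=1$. It is multiplicative because $Q_y(ab,c)=Q_y(a,bc)\,Q_y(b,c)$ for $b\ne0$. We have $|\sigma_y(a)|\asymp|a|_y$, and applying this to powers of $a$ gives equality.

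\medskip
\emph{Step 3. For $h\in A_1$, the function $h^\alpha:\alpha y\mapsto\sigma_y(h(y))$ belongs to $A_2$.}

For large $c$, the function $L(cT_1)$ has no zero, so it is a unit of $A_2$. If $|f'|_{U_1}\le1$, then \eqref{eval} and Step 1 show that
\begin{equation}\label{limit}
L(cf)/L(cT_1)\longrightarrow(f')^\alpha
\end{equation}
uniformly on $U_2(k_2)$. Since $A_2$ is complete for the supremum norm, $(f')^\alpha\in A_2$. Taking $f=aT_1$ with $0<|a|\le1$ shows that $a^\alpha$ lies in $A_2$, where it is a unit. So the functions $h$ with $h^\alpha\in A_2$ form a $k_1$-subalgebra of $A_1$ containing all derivatives.

If the characteristic is not $2$, this subalgebra contains $T_1=(T_1^2/2)'$, and then every $h=(hT_1)'-T_1h'$. In characteristic $2$, let $|h|_{U_1}\le1$. Since $h^2=(h^2T_1)'$, formula \eqref{limit} and (d) express $(h^\alpha)^2$ as a uniform limit of squares of elements of $A_2$. These elements converge uniformly to $h^\alpha$.

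\medskip
\emph{Step 4. Conclusion.} For $a\in k_1^\times$, the unit $a^\alpha$ has $p^n$-th roots in $A_2$ for all $n$. By Lemma \ref{rigid}(2) and the connectedness of $U_2$, it is constant. So $\sigma=\sigma_y$ and $s=s(y)$ do not depend on $y$.

The same construction for $\varphi^{-1}$ gives $\sigma':k_2\to k_1$, whose exponent is $1/s$ by (a). The endomorphism $\mu=\sigma'\sigma$ is isometric, and $\mu\circ T_1\in A_1$. So $\mu$ is given near $0$ by a power series, whose linear term is non-zero because $\mu$ is isometric. By Lemma \ref{rigid}(1), $\mu$ is the identity. Likewise $\sigma\sigma'$ is the identity. The two maps between $A_1$ and $A_2$ are therefore mutually inverse.
\end{proof}

\subsection{Proof of Theorem A}

Proposition \ref{ring} gives an isomorphism $(k_1,U_1)\iso(k_2,U_2)$. It agrees with $\alpha$ on rigid points, and hence everywhere. The interiors of the domains $U_1$ cover $X_1$, and by Lemma \ref{rigid}(1) these isomorphisms agree on overlaps. So $\alpha$ underlies an isomorphism $(k_1,X_1)\iso(k_2,X_2)$.

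The same holds for all corresponding finite coverings. The resulting isomorphisms commute with the covering maps. This follows from Lemma \ref{rigid}(1) again, since an étale map is a local isomorphism at rigid points.

The map $\alpha:X_1\to X_2$ depends only on the outer class of $\varphi$, and its construction is compatible with composition. If $\varphi$ comes from an isomorphism of curves, that isomorphism lifts to a $\varphi$-equivariant bijection $\widetilde X_1\to\widetilde X_2$, so its underlying map is $\alpha$. With Lemma \ref{rigid}(1), this proves injectivity.

For surjectivity, it remains to show that an automorphism $\varphi$ of $\Pi=\pit(X)$ that yields the identity of $(k,X)$ is inner. Choose $\tilde x\in\widetilde X_{[2]}$. It has the same image in $X$ as $\alpha(\tilde x)$. After composing $\varphi$ with an inner automorphism, we may assume $\alpha(\tilde x)=\tilde x$.

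Let $N$ be an open normal subgroup of finite index. Then $\alpha:X_N\to X_{\varphi(N)}$ is an isomorphism over $X$. So $\varphi(N)=N$, and $\alpha$ acts on $X_N$ as an element $g_N\in\Pi/N$ fixing $x_N$. The $g_N$ are compatible, so they come from one element $g\in D_{\tilde x}$. Equivariance gives $\varphi(h)\equiv ghg^{-1}\pmod N$ for all $h$ and $N$. Since $\Pi$ injects into its profinite completion, $\varphi$ is conjugation by $g$. \qed

\section{Examples of supple curves}

\subsection{The affine line and the disc}

The next proof pushes ramification to infinity by adding a $p$-th power. This device goes back to Abhyankar \cite{Abh}, and was used for rigid spaces by Achinger \cite{Ach}.

\begin{prop}\label{line}
In characteristic $p$, the affine line is supple. In mixed characteristic, the closed unit disc is supple.
\end{prop}

\begin{proof}
Let $x$ be a non-rigid point, and $K/\HC(x)$ a finite separable extension. By Krasner's lemma there are a projective curve $W$, a separable morphism $T:W\to\PP^1$, and a point $w$ above $x$ with $\HC(w)=K$.

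\emph{Any $T^*\in K$ close enough to $T$ is the image of $T$ under an isometric $k$-automorphism of $K$.} Indeed, if $\rho$ is less than the radius of $x$, then $T\mapsto T+S$ defines a bounded homomorphism $\theta:\HC(x)\to\HC(x)\{\rho^{-1}S\}$. After shrinking $\rho$, Hensel's lemma extends it to a bounded homomorphism $\theta:K\to K\{\rho^{-1}S\}$ with $\theta u\equiv u\bmod S$. After shrinking $\rho$ again, $|\theta u-u|\le|u|/2$ for all $u$. If $|T^*-T|\le\rho$, substituting $S=T^*-T$ gives an endomorphism of $K$ at distance at most $1/2$ from the identity. It is therefore an isometric automorphism.

Let $\Sigma\subset W$ be the finite set of poles and critical points of $T$. Choose a rational function $h$ whose set of poles is $\Sigma$, with pole orders at least those of $T$. Scale it so that $|h(w)|<1$, and put
\[
T_n=T+h^{p^n}\qquad(n\ge1).
\]
The set of poles of $T_n$ is $\Sigma$. For large $n$, the preceding paragraph shows that $T_n$ maps $w$ to $x$ and induces an extension isomorphic to $K/\HC(x)$. It remains to check that $T_n$ is étale over our curve.

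In characteristic $p$ we have $dT_n=dT$, so $T_n$ is étale over $\A^1$.

In mixed characteristic, there is $C\ge1$ with $|T|\le C\max(1,|h|)$ outside $\Sigma$. At a point where $|T_n|\le1$, we get $|h|^{p^n}\le C\max(1,|h|)$. Hence $|h|\le C$ and $|h|^{p^n-1}\le C$ there. The function $dh/dT$ is bounded on the compact set $\{|h|\le C\}$. So for large $n$,
\[
dT_n/dT=1+p^nh^{p^n-1}\,dh/dT
\]
has no zero above the unit disc.
\end{proof}

A non-proper curve is quasi-Stein, by a theorem of Liu and van der Put \cite{LvdP}, so it carries a non-constant function. By Lemma \ref{supple}(1), this proves Theorem C(1) and the first case of Theorem C(2).

\subsection{Removing ramification in mixed characteristic}

From here to the end of \S4.4, $k$ has mixed characteristic. We build coverings by patching with trivial ones, as in \cite{Lep1,Gau1}. Coverings of projective curves with prescribed behaviour outside small discs are also constructed in \cite{OAI}; we do not use that work.

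Let $y\in X(k)$ have local parameter $t$. For small $r$, let $\eta_r$ be the boundary point of the neighbourhood $\{|t|\le r\}$ of $y$.

\begin{defi}
The point $y$ is \emph{$e$-puncturable} if $t$ is an $e$-th power in $K_{\eta_r}$ for arbitrarily small $r$. It is \emph{puncturable} if this holds for every $e\ge1$.
\end{defi}

This does not depend on $t$, since units have $e$-th roots near $y$. We shall use the following fact to check it: every unit on an annulus becomes an $\ell$-th power on a connected Kummer covering of degree divisible by $\ell$.

\begin{lem}\label{remove}
Let $Z\to X$ be a finite covering by a disjoint union of curves, étale outside a finite set $S$ of $e$-puncturable points, with all ramification indices dividing $e$. If $z\in Z$ lies above a non-rigid point $x$, then $\HC(z)$ embeds in $K_x$ over $\HC(x)$.
\end{lem}

\begin{proof}
Near each $y\in S$, the covering $Z$ is a union of coverings $t=u^{e'}$ with $e'\mid e$. Choose small radii $r_y$ and a finite étale Galois covering $Y\to X$ such that $t$ is an $e$-th power at all points above each $\eta_{r_y}$. We take the discs $\{|t|\le r_y\}$ disjoint and away from $x$.

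By (F3), $Z\times_XY\to Y$ is trivial above a thin annulus $\{r_y<|t|<r_y'\}$. Replace it by the trivial covering above each disc $\{|t|<r'_y\}$. The result is finite étale over $X$, and it dominates $Z$ near $x$.
\end{proof}

\begin{lem}\label{accum}
A rigid point that is an accumulation point of $\ell$-puncturable points is puncturable.
\end{lem}

\begin{proof}
Identify a neighbourhood of the point with $\{|t|<1\}\subset\PP^1$, the point being $t=0$. Fix $e\ge2$ and $d\ge\max(2e,\ell)$. Let $g\in\mathfrak S_d$ be a product of two disjoint $e$-cycles. It is even, so it is a product of $\ell$-cycles, say $n$ of them. By Riemann's existence theorem, any $n+1$ distinct points of $\PP^1(k)$ are the branch points of a covering of degree $d$, possibly disconnected, with monodromy of the type of $g$ at the first point and an $\ell$-cycle at each of the others.

By \cite[Theorem 2.1]{Lut}, there is $\delta>0$, depending only on $d$ and $|p|$, such that every étale covering of degree $d$ of a disc of radius $\rho$ is trivial over the concentric disc of radius $\delta\rho$.

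Take such a covering $Z^{\mathrm{out}}$, branched at $0,b_1,\dots,b_n$, where the $b_j$ are $\ell$-puncturable. Choose the $b_j$ so close to $0$ that $Z^{\mathrm{out}}$ is trivial over $\{|t|>1/2\}$. For small $r$, it is a union of Kummer coverings over $\{0<|t|<2r\}$, whose degrees are the cycle lengths of $g$.

Take another such covering $Z^{\mathrm{in}}$, branched at $\infty,a_1,\dots,a_n$, where the $a_j$ are $\ell$-puncturable. Its normalised pull-back by $t=u^e$ is étale at infinity. So if the $a_j$ are close enough to $0$, that pull-back is trivial over $\{|t|>r/2\}$. Then $Z^{\mathrm{in}}$ is a union of Kummer coverings there, with the same degrees as before.

Glue $Z^{\mathrm{in}}$ over $\{|t|<2r\}$, $Z^{\mathrm{out}}$ over $\{r/2<|t|<1\}$, and the trivial covering over the rest of $X$. The result is ramified only above the $a_j$ and $b_j$, with indices dividing $\ell$. By Lemma \ref{remove}, $t$ is an $e$-th power in $K_{\eta_r}$.
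\end{proof}

\begin{prop}\label{dense}
If the $\ell$-puncturable points are dense in $X(k)$, then $X$ is supple.
\end{prop}

\begin{proof}
By Lemma \ref{accum}, every rigid point is puncturable. Let $x$ be non-rigid and $K/\HC(x)$ finite. Choose a connected affinoid neighbourhood $U$ of $x$. By weak approximation and Krasner's lemma, there is a monic separable polynomial over the fraction field of $\OO(U)$ that defines $K$ at $x$ and splits completely at each point of the topological boundary of $U$.

The associated normalised covering of $U$ is étale outside finitely many rigid points. It is trivial near the topological boundary, so it extends trivially to $X$. By Lemma \ref{remove}, $K$ embeds in $K_x$.
\end{proof}

\subsection{Curves with boundary or with an annular cusp of finite length}

We use Runge's theorem in the following form (\cite[3.5.2]{Ray}; see \cite[Theorem 1.5]{Boj}). If an affinoid domain of a projective curve has connected complement, then the rational functions whose only pole is a given rigid point of that complement are dense in its algebra.

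\begin{prop}
If $X$ has a boundary point, or a cusp that is an annulus of finite length, then $X$ is supple.
\end{prop}

\begin{proof}
Let $y\in X(k)$, and let $B_0$ be a small closed disc about $y$, identified with the unit disc by a coordinate $u$.

Using a triangulation, choose a connected open set $V\subset X$ with finite skeleton that contains $B_0$ and the boundary point, or the whole cusp. Choose it so that it is attached to the rest of $X$ along finitely many annular ends $C_1,\dots,C_n$. Glue a disc along each $C_j$, and fill the missing branches and the cusp with discs. This gives a projective curve $\overline V$. A disc that fills a missing branch, or a cusp of finite length, contains a rigid point $\infty$ outside the closure of $V$.

For $1\le j\le n$, let $B_j\subset\overline V$ be a closed disc made of the part added at $C_j$ and a terminal subannulus of $C_j$. By Runge's theorem there is a rational function $g$, with its only pole at $\infty$, such that
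\[
|g-u^{p+1}|_{B_0}<1,\qquad|g|_{B_j}<1\quad(1\le j\le n).
\]
It is bounded on $V$. Let $\zeta_p$ be a primitive $p$-th root of unity and $\varpi=(\zeta_p-1)^p$. For large $N$, the function $a=1+p^{N-1}\varpi g$ is a unit on $V$.

On each of $B_0,\dots,B_n$, the binomial series gives $a=(1+\varpi g_1)^{p^{N-1}}$ with $|g_1-g|<1$. So the torsor $z^{p^N}=a$ is trivial on the terminal subannuli, and it extends to a finite étale covering of $X$. Above the top of $B_0$, its residue curves are Artin--Schreier curves $v^p-v=u^{p+1}$, which have positive genus.

Apply this to two small discs about $y$, of radii $r'<r$. In some finite étale covering, $[\eta_{r'},\eta_r]$ then lifts to an arc with endpoints of positive genus. The covering of Lemma \ref{path} has monodromy of order $\ell$ along that arc. So $t$ is an $\ell$-th power in $K_{\eta_\rho}$ for some $\rho\in(r',r)$. Hence $y$ is $\ell$-puncturable, and Proposition \ref{dense} applies.
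\end{proof}

This completes the proof of Theorem C(2).

\subsection{Curves over $\C_p$}

The idea of creating skeleton near a zero of a Hodge--Tate form is due to Lepage \cite{Lep2,Lep3}. The version below puts no condition on the order of the zero.

\begin{lem}\label{zero}
Let $X$ be an algebraic curve whose compactification $\overline X$ has genus at least $2$. Let $S\subset X(k)$ be a finite set of puncturable points, and let $\xi\in\HH^1(X\setminus S,\Z_p(1))$ be an algebraic class with $\omega(\xi)\ne0$. Then every zero $y\in X\setminus S$ of $\omega(\xi)$ is $\ell$-puncturable.
\end{lem}

\begin{proof}
By Lemma \ref{HT}, we have $\xi=\kappa(1+t^m)$ near $y$, for a suitable local parameter $t$ and some $m\ge2$. Let $B=\{|t|<r\}$, with $r\in|k^\times|$ small. Let $B_n$ be a component of the covering $z^{p^n}=1+t^m$ of $B$.

\emph{For large $n$, $B_n$ is not an open disc.} Suppose it is one. Identify it with the open unit disc, with coordinate $u$, so that the points above $y$ are $0,u_1,\dots,u_d$. Let $\zeta$ be a primitive $m$-th root of unity. The automorphism $\iota:(t,z)\mapsto(\zeta t,z)$ fixes all these points, so it preserves $B_n$. The function $\iota^*u-u$ is bounded by $1$, vanishes at these points, and has derivative $\zeta-1$ at $0$. Therefore
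\[
|\zeta-1|\le\prod_j|u_j|.
\]
On the other hand, $t$ is $u\prod_j(u-u_j)$ times a unit of constant absolute value $r$. So $|(dt/du)(0)|\ge r|\zeta-1|$. By the inverse function theorem, $B_n\to B$ has a section over $\{|t|<r|\zeta-1|^2\}$. This disc does not depend on $n$. By Lemma \ref{rigid}(2), $1+t^m$ has a $p^n$-th root on it for only finitely many $n$. This proves the claim.

Fix a large $n$. Let $Z$ be the component containing $B_n$ of the smooth compactification of the torsor $\xi\bmod p^n$. Then $S^\an(Z)$ meets $B_n$. Otherwise $B_n$ would lie in a component of $Z\setminus S^\an(Z)$, which is an open disc. By (F5), that disc maps into an open disc of $\overline X\setminus S^\an(\overline X)$. But under a non-constant morphism of discs, the components of the preimage of an open subdisc are open discs.

The image of $S^\an(Z)$ in $\overline X$ is connected, and it meets both $B$ and $S^\an(\overline X)$. So above a thin annulus $\{r<|t|<r'\}$ there is an annulus whose skeleton lies in an edge of $S^\an(Z)$. By (F5), $t$ becomes an $\ell$-th power above this annulus in some finite étale covering $Z'\to Z$. Over $X$, the covering $Z'$ is ramified only at $S$. By Lemma \ref{remove}, $t$ is an $\ell$-th power in $K_{\eta_\rho}$ for $r<\rho<r'$.
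\end{proof}

\begin{prop}\label{hyp}
Over $\C_p$, a curve with a non-constant morphism to a hyperbolic algebraic curve is supple.
\end{prop}

\begin{proof}
By Lemma \ref{supple}(1), it is enough to treat an algebraic curve $X$ whose compactification $\overline X$ has genus at least $2$. Choose classes $\xi,\xi'\in\HH^1(\overline X,\Z_p(1))$ such that $f=\omega(\xi)/\omega(\xi')$ is non-constant.

Each point of $X\cap f^{-1}(\PP^1(\Q))$ is a zero of a non-zero form $\omega(a\xi+b\xi')$ with $a,b\in\Z$. By Lemma \ref{zero} it is $\ell$-puncturable. Since $f$ is open, this set has no isolated point. By Lemma \ref{accum}, all its points are puncturable.

Let $c\in\overline\Q\setminus\Q$ have minimal polynomial $P$, of degree $d$. By partial fractions there are integers $M\ne0$ and $m_0,\dots,m_d$ such that
\[
\frac{M\,P(T)}{\prod_{j=0}^d(T-j)}=\sum_{j=0}^d\frac{m_j}{T-j}.
\]
The function $\prod_j(f-j)^{m_j}$ is a unit on $X$ outside finitely many puncturable points. Its logarithmic differential is non-zero and vanishes on $f^{-1}(c)$. By Lemma \ref{zero}, the points of $X\cap f^{-1}(c)$ are $\ell$-puncturable. As $\overline\Q$ is dense in $\C_p$, Proposition \ref{dense} applies.
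\end{proof}

\begin{proof}[End of the proof of Theorem C]
Let $X$ be a curve of finite genus over $\C_p$. By part (2), we may assume that every bounded function on $X$ is constant. A theorem of Liu \cite[\S4]{Liu} states that a curve of finite genus with this property is the complement of a compact set of rigid points in a projective curve.

So either $X$ is contained in a hyperbolic algebraic curve, and Proposition \ref{hyp} applies, or $X$ is $\PP^1$, $\A^1$, $\mathbb G_m$ or a projective curve of genus $1$. These last curves have abelian tempered groups.
\end{proof}

\subsection{Consequences and remaining cases}

\begin{proof}[Proof of Proposition B]
The half-planes are non-proper and lie in $\PP^1\setminus\{0,1,\infty\}$, so they are supple. By Theorem A, an outer isomorphism comes from a unique $\sigma:k_1\iso k_2$ together with a unique $k_2$-isomorphism $\mathfrak D_{k_2/\sigma(F_1)}\iso\mathfrak D_{k_2/F_2}$. By results of Berkovich \cite{Ber3} and Alon \cite{Al}, recalled in \cite[\S3.2]{Gau1}, two half-planes over $k_2$ are $k_2$-isomorphic only if their local fields are equal, and $\mathrm{Aut}_{k_2}(\mathfrak D_{k_2/F_2})=\mathrm{PGL}_2(F_2)$.
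\end{proof}

\begin{coro}\label{vicinal}
Every supple analytically hyperbolic curve is analytically anabelian in the sense of \cite{Gau1}. In characteristic $p$, every analytically hyperbolic curve is analytically anabelian.
\end{coro}

\begin{proof}
For each open edge of $S^\an(X)$, we must find a finite covering and a closed edge of its skeleton whose prime-to-$p$ group maps onto an open subgroup of the group of the open edge.

Let $w$ be the node of the open edge, and $x$ a point of type $2$ on it. Take a finite Galois covering $Y$ in which the points above $x$ have positive genus. The points above $w$ are nodes of $Y$ as well \cite[\S3.3]{Gau1}. So a lift of $[w,x]$ joins two nodes, and it is a union of closed edges of $S^\an(Y)$. The annulus of such an edge is finite over a subannulus of the cusp. Its prime-to-$p$ group therefore has open image.

In characteristic $p$, a curve is either supple or proper, and a proper curve has no cusp.
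\end{proof}

Two kinds of non-proper curves with non-abelian tempered group remain outside our results, both in mixed characteristic:
\begin{itemize}
\item over $\C_p$, the curves of infinite genus that have no boundary, no annular cusp of finite length, and no non-constant morphism to a disc or to a hyperbolic algebraic curve. We do not know whether they are all supple;
\item over a field strictly larger than $\C_p$, the curves not covered by Theorem C(2). The algebraic ones among them show that the ground field cannot always be recovered, so one can only hope for a reconstruction up to extension of scalars.
\end{itemize}

\end{document}
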